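\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Complemented subspaces]{Complemented subspaces of nuclear Fr\'echet spaces with a regular basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complemented subspace of a nuclear Fr\'echet space with a regular basis has a basis. This solves Pe\l czy\'nski's problem for regular bases, with no further condition on the K\"othe matrix. It follows that every continuous projection on such a space is similar to a coordinate projection.
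\end{abstract}

\maketitle

\section{Introduction and main results}

The last few years have brought new work on a question asked by Pe\l czy\'nski in 1970 \cite{Pe}: does every complemented subspace of a nuclear Fr\'echet space with a basis have a basis? Nuclear Fr\'echet spaces without bases exist \cite{MZ}, and the answer is negative for Schwartz spaces \cite{Ta}.

We study this question for regular bases. Following Dragilev \cite{Dr}, a basis $(e_m)$ is called \emph{regular} if, for some increasing fundamental sequence of norms, each ratio $|e_m|_{k+1}/|e_m|_k$ is non-decreasing in $m$. Power series spaces, and in particular the space $s$ of rapidly decreasing sequences, have regular bases. Is regularity by itself enough for a positive answer? Our main result shows that it is, over both the real and the complex field.

\begin{theorem}\label{main}
Every complemented subspace of a nuclear Fr\'echet space with a regular basis has a basis.
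\end{theorem}

This leads to a description of all projections.

\begin{theorem}\label{similar}
Suppose $E$ is a nuclear Fr\'echet space with a regular basis $(e_m)$, and $P$ is a continuous projection on $E$. Then there exist an automorphism $T$ of $E$ and a set $I\subset\N$ such that $TPT^{-1}e_m=e_m$ for $m\in I$, and $TPT^{-1}e_m=0$ for $m\notin I$.
\end{theorem}

We mention the earlier results closest to these. Power series spaces of finite type were handled by Mityagin and Henkin \cite{MH}, and tame power series spaces by Dubinsky and Vogt \cite{DV}. Dronov and Kaplitskii \cite{DK} (see also \cite{Vo}) treated regular bases of class $(d_1)$, which includes $s$. The recent preprint \cite{X} is devoted to the classes $(d_1)$ and $(d_2)$. It also examines arguments based on interpolation on cones, among them an approach proposed for arbitrary regular bases, and finds that estimates they require fail. We use none of these results.

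Writing $a_k(m)=|e_m|_k$, the two classes are defined by
\[
(d_1)\ \ \exists p\,\forall q\,\exists r:\ a_q^2=O(a_pa_r),\qquad
(d_2)\ \ \forall p\,\exists q\,\forall r:\ a_pa_r=O(a_q^2).
\]
A regular basis need not belong to either. For example, take $\log a_k(m)=\sum_{i\le k}m^{2+\theta(m)/i}$, where $\theta(m)=\sin\log\log(m+15)$. Then $(d_1)$ fails along $\{\theta\ge1/2\}$, and $(d_2)$ fails along $\{\theta\le-1/2\}$.

Our method starts from the work of Oikhberg and Rosendal \cite{OR} on operator spaces. Their spaces are graphs of a single diagonal operator, and so carry two Hilbert norms. Diagonalizing one norm with respect to the other gives each subspace a canonical basis. A comparison of singular values then identifies a complemented subspace with the span of a subsequence \cite[Section 4 and Corollary 5.3]{OR}. (Diagonalization of two norms also underlies \cite{MH}.) A K\"othe space is the graph of a whole sequence of diagonal operators, and we have to serve all of them at once. We therefore repeat the diagonalization at every scale, inside the pieces produced by the previous scale. The new ingredients are the choice of scales (Lemma~\ref{weights}) and a way to keep the errors from accumulating (Theorem~\ref{nest}).

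Here is the plan of the paper. Section~\ref{kothe} collects background on K\"othe spaces. In Section~\ref{loss} we replace the given norms by weights on which a projection loses only a constant factor. Section~\ref{nested} contains the main construction, which takes place in a Hilbert space. It is applied in Section~\ref{flags} to obtain two flags of subspaces, and these are combined into a biorthogonal system in Section~\ref{system}. Theorems \ref{main} and \ref{similar} are proved in Section~\ref{proofs}.

\section{Introduction into regular K\"othe spaces}\label{kothe}

We need three classical facts. For the first two, see \cite[Chapter 28]{MV}.
\begin{enumerate}
\item (Dynin--Mityagin) Every basis of a nuclear Fr\'echet space is absolute. Thus the space consists of the sequences $z$ for which all $|z|_k=\sum_m|z(m)|a_k(m)$ are finite, where $a_k(m)=|e_m|_k$.
\item (Grothendieck--Pietsch) If such a space is nuclear, then for each $k$ there exists $l$ with $\sum_m a_k(m)/a_l(m)<\infty$.
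\item (Crone--Robinson \cite{CR}, Kondakov \cite{Ko}) If a nuclear Fr\'echet space has a regular basis, then any of its bases can be carried onto any other by an automorphism, after a permutation and a rescaling.
\end{enumerate}

From now on, $E$ and $P$ are as in Theorem~\ref{similar}.

\begin{lemma}\label{normal}
The weights $a_k$ can be chosen so that, for every $k$, the ratio $a_{k+1}(m)/a_k(m)$ is non-decreasing in $m$, constant for $m\le k$, and at least $4^km^2$, and so that $|Pz|_k\le|z|_{k+1}$.
\end{lemma}

\begin{proof}
Let $(b_l)$ be the original weights. A summable non-increasing sequence is $O(1/m)$. Hence, by (2), for each $l$ we have $b_{l'}(m)/b_l(m)\ge cm^2$ for large $l'$ and some $c>0$. Set $a_1=b_1$, and suppose $a_k$ is eventually a multiple of $b_l$. Pick $l'>l$ as above, so large that $P$ is bounded from the $b_{l'}$-norm to the $b_l$-norm. Let $a_{k+1}(m)=Ma_k(m)\,b_{l'}(m\vee k)/b_l(m\vee k)$, with $M$ large.
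\end{proof}

Extend $\log a_k$ to $[1,\infty)$ by linear interpolation. For $j\in\N$ and $x,y\ge1$, put
\[
K_j(y,x)=\inf_k\frac{a_{k+j}(x)}{a_k(y)} .
\]
On a bounded set, $a_k(x)/a_k(y)$ is independent of $k$ for large $k$. Hence only finitely many $k$ matter there, and $K_j$ is positive and continuous. The matrix of $P$ satisfies $|P_{nm}|\le K_1(n,m)$. Directly from the definition,
\begin{equation}\label{compose}
K_i(z,y)K_j(y,x)\le K_{i+j}(z,x),\qquad K_1(x,x)\ge4\fl{x}^2 .
\end{equation}
In particular,
\begin{equation}\label{round}
K_j(z,y)K_j(y,x)\le\fl{y}^{-2}K_{2j+1}(z,x).
\end{equation}
Regularity gives an inequality in the opposite direction.

\begin{lemma}\label{between}
If $y$ lies between $x$ and $z$, then $K_1(z,x)\le K_1(z,y)K_1(y,x)$.
\end{lemma}

\begin{proof}
It suffices to find, for given $k$ and $l$, an index $r$ with
\[
\frac{a_{r+1}(x)}{a_r(z)}\le\frac{a_{k+1}(y)}{a_k(z)}\cdot\frac{a_{l+1}(x)}{a_l(y)} .
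\]
Take $r=\max\{k,l\}$ if $x\le y\le z$, and $r=\min\{k,l\}$ if $z\le y\le x$. By monotonicity of the ratios, if $r=k$ we have $a_{k+1}(x)/a_{l+1}(x)\le a_{k+1}(y)/a_{l+1}(y)$. If $r=l$, we have $a_l(y)/a_k(y)\le a_l(z)/a_k(z)$. Either inequality implies the required one.
\end{proof}

\section{Weights with constant loss}\label{loss}

Put $h_k=\log a_{6k}$, $g_k=h_{k+1}-h_k$, and $\gamma=\min_kg_k$. Each $g_k$ is non-decreasing, and $g_k\ge k$. Thus $\gamma$ is continuous and non-decreasing, and
\begin{equation}\label{gamma}
(4\fl{x}^2)^6\le e^{\gamma(x)}\le K_{12}(x,x).
\end{equation}
All functions in this section are piecewise linear, and statements about derivatives hold off a discrete set. Note that $h_k'\le h_{k+1}'$.

Let $k(x)$ be the least index with $g_{k(x)}(x)=\gamma(x)$. Multiply all the weights $a_k(x)$ by $\exp(-\int_1^xh'_{k(\xi)}(\xi)\,d\xi)$. This amounts to rescaling the basis, and affects none of the above. So we assume henceforth that $h'_{k(x)}(x)=0$.

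For $t\ge\gamma(1)$, let $\tau_t=\max\{x:\gamma(x)\le t\}$. For $x\le\tau_t$, denote by $k^-(x,t)$ and $k^+(x,t)$ the least and the greatest $k$ with $g_k(x)\le t$. Define
\[
V_t^+(x)=\int_1^{x\wedge\tau_t}h'_{k^+(\xi,t)+1}(\xi)\,d\xi,\qquad
V_t^-(x)=-\int_1^{x\wedge\tau_t}h'_{k^-(\xi,t)}(\xi)\,d\xi .
\]
Since $k^-\le k(\cdot)\le k^+$, these functions are non-decreasing. For $t'\ge t$, the differences $V^\pm_{t'}-V^\pm_t$ are non-decreasing as well. Furthermore, $\sup_tV_t^\pm(x)<\infty$ for each $x$, because on $[1,x]$ the derivative $h_k'$ is independent of $k$ for large $k$.

The next lemma shows that these weights carry the same information as the kernels $K_j$.

\begin{lemma}\label{weights}
Let $1\le x\le y$, and write $\Delta V=V(y)-V(x)$.
\begin{enumerate}
\item If $t\ge\gamma(y)$, then $K_6(y,x)\le e^{t-\Delta V_t^+}$ and $K_6(x,y)\le e^{t-\Delta V_t^-}$. In particular, both kernels are at most $e^{\gamma(y)}$.
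\item For every $C\in\N$,
\[
\inf_{t\ge\gamma(y)}e^{Ct-\Delta V_t^+}\le K_{6C+6}(y,x),\qquad
\inf_{t\ge\gamma(y)}e^{Ct-\Delta V_t^-}\le K_{6C+6}(x,y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=k^+(x,t)$. On $[x,y]$ we have $k^+\le k$, with equality exactly where $g_k\le t$. Hence $h'_{k^++1}\le h_k'+(g_k\wedge t)'$, and
\[
\Delta V_t^+\le\Delta h_k+t-g_k(x)=t+h_k(y)-h_{k+1}(x).
\]
Similarly, for $k=k^-(x,t)$ we have $h'_{k^-}\ge h'_{k+1}-(g_k\wedge t)'$. Therefore $\Delta V_t^-\le t+h_k(x)-h_{k+1}(y)$.

(2) Fix $k$, and let $i$ range over $\{k,\dots,k+C-1\}$. Put $t=\min_ig_i(y)$ and $\psi=\sum_i(g_i\wedge t)$. At each point of $[x,y]$ some $i$ satisfies $g_i\le t$. Every such $i$ lies in $[k^-,k^+]$, and only such $i$ contribute to $\psi'$. Consequently,
\[
h'_{k^++1}\ge h_k'+\psi',\qquad h'_{k^-}\le h'_{k+C}-\psi' .
\]
Now $\psi(y)=Ct$, while $\psi(x)\le h_{k+C}(x)-h_k(x)$. Integration gives
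\[
Ct-\Delta V_t^+\le h_{k+C}(x)-h_k(y),\qquad Ct-\Delta V_t^-\le h_{k+C}(y)-h_k(x).
\]
To compare with $a_l$ and $a_{l+6C+6}$, take $k=\lceil l/6\rceil$.
\end{proof}

\section{Nested projections in a Hilbert space}\label{nested}

In this section only, $P$ is an arbitrary orthogonal projection on $\ell_2$, and all projections are orthogonal. For $x\in[1,\infty]$, $Q_x$ is the projection onto the coordinates $m\le x$.

A \emph{weight} is a continuous non-decreasing real function on $[1,\infty]$. Put $\|z\|_V=\|(e^{V(m)}z(m))_m\|$. We write $\|T\|_{V\to W}$ for the corresponding operator norm, and $\|T\|_V$ when $W=V$.

\begin{theorem}\label{nest}
Let $t_s=2^{s-1}t_1$, where $t_1\ge4$. Suppose $V_0=0,V_1,V_2,\dots$ are weights such that $\sup_sV_s(x)<\infty$ for each finite $x$, and for $s\ge1$:
\begin{enumerate}
\item $V_s(1)=0$, and $V_s-V_{s-1}$ is non-decreasing;
\item $V_s$ takes at most $e^{t_s}$ values on $\N$;
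\item $\|P\|_{V_s}\le e^{t_s}$.
\end{enumerate}
Then there exist $\Lambda$ and an increasing family of projections $q_x\le P$ such that, for $s\ge1$ and $1\le x\le y<\infty$,
\begin{equation}\label{nestest}
\max\{\|(1-Q_y)q_x\|,\|(P-q_y)Q_x\|\}\le e^{\Lambda t_s+V_s(x)-V_s(y)} .
\end{equation}
\end{theorem}

The proof requires four lemmas.

\begin{lemma}\label{lower}
Suppose a weight $V$ takes the values $v_1<\dots<v_n$ on $\N$. Let $T_{ij}$ be the blocks of an operator $T$ with respect to the level sets of $V$, and suppose $\|T_{ij}\|\le\beta\min\{1,e^{v_j-v_i}\}$. (This holds if $\|T\|,\|T\|_V\le\beta$.) Then $\|T\|_W\le n\beta$ for every weight $W$ such that $V-W$ is non-decreasing.
\end{lemma}

\begin{proof}
$W$ is constant on the level sets of $V$, and each of the $n\times n$ blocks of $e^WTe^{-W}$ has norm at most $\beta$.
\end{proof}

For $c\in[1,\infty]$, put $V^{\wedge c}(x)=V(x\wedge c)$ and $V^{\vee c}(x)=V(x\vee c)$. We measure how well an operator $H$ cuts $P$ at $c$ by
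\[
\kappa_V(H,c)=\max\{\|H\|_{V^{\wedge c}\to V},\ \|P-H\|_{V\to V^{\vee c}}\}.
\]
This quantity dominates $\|H\|_V$, and does not change when a constant is added to $V$. We abbreviate $\kappa_{V_s}$ to $\kappa_s$. By Lemma~\ref{lower}, $P$ has norm at most $e^{2t_s}$ for the weights $V_s^{\wedge c}$ and $V_s^{\vee c}$. Since $P-PQ_cP=P(1-Q_c)P$, it follows that
\begin{equation}\label{sharp}
\kappa_s(PQ_cP,c)\le e^{3t_s}.
\end{equation}

We turn positive operators into projections by the usual spectral rounding.

\begin{lemma}\label{rounding}
If $0\le H\le P$ and $\kappa_V(H,c)\le\beta$, where $\beta\ge1$, then the projection $q=1_{[1/2,1]}(H)$ satisfies $\kappa_V(q,c)\le9\beta^2$.
\end{lemma}

\begin{proof}
Assume $V(c)=0$. We have $q=H+H\eta(H)(P-H)$, where $\eta(\lambda)=1/\lambda$ for $\lambda\ge1/2$ and $\eta(\lambda)=-1/(1-\lambda)$ otherwise. Splitting vectors at $c$, we see that $\|P-H\|_{V^{\wedge c}\to0}$ and $\|H\|_{0\to V^{\vee c}}$ are at most $\beta+1$. As $|\eta|\le2$, we obtain $\|q-H\|_{V^{\wedge c}\to V^{\vee c}}\le8\beta^2$. It remains to note that $V^{\wedge c}\le V\le V^{\vee c}$.
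\end{proof}

The next lemma is the construction of the canonical basis in \cite{OR}, stated in terms of spectral projections. It produces any number of nested cuts for a fixed price, but controls only one weight.

\begin{lemma}\label{canonical}
Suppose $u\le v\le P$ are projections, $a\le b$, and $\kappa_V(u,a)$, $\kappa_V(v,b)$ are at most $\beta$, where $\beta\ge1$. Then there exists an increasing family of projections $u\le r_c\le v$ $(a\le c\le b)$ with $\kappa_V(r_c,c)\le5\beta$.
\end{lemma}

\begin{proof}
Let $p=v-u$, so that $\|p\|_V\le2\beta$. On $\ran p$, the form $\|z\|_V^2$ is given by the positive operator $pe^{2V}p$. Let $p_c\le p$ be its spectral projection for $[0,e^{2V(c)}]$, and set $r_c=u+p_c$.

On $\ran p$, the projections $p_c$ and $p-p_c$ are orthogonal for both norms. Hence $\|p_c\|_V,\|p-p_c\|_V\le2\beta$. Moreover, $\|z\|_V\le e^{V(c)}\|z\|$ on $\ran p_c$, and the reverse inequality holds on $\ran(p-p_c)$. Splitting vectors at $c$ yields
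\[
\|p_c\|_{V^{\wedge c}\to V}\le2\beta+1,\qquad\|p-p_c\|_{V\to V^{\vee c}}\le4\beta .
\]
Finally, $\|u\|_{V^{\wedge c}\to V}$ and $\|P-v\|_{V\to V^{\vee c}}$ are at most $\beta$.
\end{proof}

Between two such cuts we can insert one that is good for all the lower weights. For those weights, the bound does not depend on the previous steps.

\begin{lemma}\label{sharpen}
Suppose $u\le v\le P$ are projections, $a<c<b$, and $\kappa_s(u,a)$, $\kappa_s(v,b)$ are at most $e^{8t_s}$. Suppose also that $V_s-V_{s-1}$ increases by at least $25t_s$ on each of $[a,c]$ and $[c,b]$. Then there exists a projection $u\le q\le v$ such that
\[
\kappa_s(q,c)\le e^{51t_s},\qquad\kappa_r(q,c)\le e^{7t_r}\quad(1\le r<s).
\]
\end{lemma}

\begin{proof}
Write $\beta=e^{8t_s}$, $p=v-u$, $v'=P-v$, $Q=Q_c$, and $Q'=1-Q$. Let $H=u+pQp$ and $q=1_{[1/2,1]}(H)$. Then $u\le q\le v$, and
\begin{equation}\label{identity}
PQP-H=-v(Q'u)-(uQ')p+v(Qv')+(v'Q)P .
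\end{equation}
Fix $1\le r\le s$. Let $V=V_s-V_s(c)$ and $W=V_r-V_r(c)$. Put $\lambda=25t_s$ if $r<s$, and $\lambda=0$ if $r=s$. The function $V-W$ is non-decreasing and vanishes at $c$. It is at most $-\lambda$ at $a$, and at least $\lambda$ at $b$. Hence
\[
V^{\wedge a}\le W^{\wedge c}-\lambda,\qquad V^{\vee b}\ge W^{\vee c}+\lambda .
\]
Denote the norm $\|\cdot\|_{W^{\wedge c}\to W^{\vee c}}$ by $\|\cdot\|_*$. It dominates the ordinary norm, and coincides with it on operators of the form $QTQ'$. Since $W\le V$ to the right of $c$, and $V\le W$ to the left of $c$, we obtain
\[
\|Q'u\|_*\le\beta e^{-\lambda},\qquad\|v'Q\|_*\le\beta e^{-\lambda}.
\]
Next, $uQ'=QuQ'+(Q'u)Q'$ and $\|uQ'\|=\|Q'u\|$. Therefore $\|uQ'\|_*\le2\beta e^{-\lambda}$. In the same way, $\|Qv'\|_*\le2\beta e^{-\lambda}$.

By Lemma~\ref{lower}, the operators $v$, $p$ and $P$ have norm at most $2\beta^2$ for the weights $W^{\wedge c}$ and $W^{\vee c}$. Thus \eqref{identity} gives $\|PQP-H\|_*\le12\beta^3e^{-\lambda}$. By \eqref{sharp} and Lemma~\ref{rounding},
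\[
\kappa_r(q,c)\le9\big(e^{3t_r}+12e^{24t_s-\lambda}\big)^2 .
\]
As $t_r\ge4$, both estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nest}]
Fix $S\in\N$. We first obtain \eqref{nestest} for $s\le S$, with $\Lambda=302$.

We construct a finite set of \emph{cuts} $c\in[1,\infty]$, and projections $\tilde q_c$ increasing with $c$, in stages $s=S,S-1,\dots,1$. At the start of stage $s$, each existing cut will satisfy
\begin{equation}\label{invariant}
\kappa_r(\tilde q_c,c)\le e^{7t_r}\qquad(1\le r\le s).
\end{equation}
Initially the cuts are $1$ and $\infty$, with $\tilde q_1=0$ and $\tilde q_\infty=P$.

At stage $s$, consider consecutive cuts $a<b$. Let $\ell$ be the increment of $V_s-V_{s-1}$ on $[a,b]$. If $\ell<100t_s$, do nothing. Otherwise let $n=\fl{\ell/(50t_s)}$, and choose points
\[
a=c_0<c_{1/2}<c_1<\dots<c_n=b
\]
which divide this increment into $2n$ equal parts. Each part is at least $25t_s$, and less than $50t_s$. Lemma~\ref{canonical} gives nested projections $r_c$ between $\tilde q_a$ and $\tilde q_b$, with $\kappa_s(r_c,c)\le e^{8t_s}$. For $0<i<n$, declare $c_i$ a cut. Obtain $\tilde q_{c_i}$ by applying Lemma~\ref{sharpen} to $r_{c_{i-1/2}}$ and $r_{c_{i+1/2}}$.

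The projections remain nested, and \eqref{invariant} holds for the next stage. After stage $s$, every cut satisfies $\kappa_s(\tilde q_c,c)\le e^{51t_s}$, and $V_s-V_{s-1}$ increases by at most $100t_s$ between consecutive cuts.

When all stages are complete, put $q_x=\tilde q_a$, where $a$ is the last cut not exceeding $x$. We claim that, for $0\le s\le S$ (with $t_0=t_1/2$),
\begin{equation}\label{bj}
\begin{split}
\|z\|_{V_s}&\le e^{302t_s+V_s(x)}\|z\|\qquad(z\in\ran q_x),\\
\|(P-q_x)z\|&\le e^{302t_s-V_s(x)}\|z\|_{V_s}\qquad(z\in\ell_2).
\end{split}
\end{equation}
This is trivial for $s=0$. For $s\ge1$, let $a\le x<b$ be consecutive cuts after stage $s$, so that $\tilde q_a\le q_x\le\tilde q_b$. Put $V=V_s-V_s(x)$ and $W=V_{s-1}-V_{s-1}(x)$. Then $V^{\wedge b}\le W+100t_s$ and $W\le V^{\vee a}+100t_s$. For $z\in\ran q_x$,
\[
\|z\|_V=\|\tilde q_bz\|_V\le e^{51t_s}\|z\|_{V^{\wedge b}}\le e^{151t_s}\|z\|_W .
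\]
For arbitrary $z$, the vector $z'=(P-\tilde q_a)z$ satisfies $(P-q_x)z'=(P-q_x)z$ and $\|z'\|_W\le e^{151t_s}\|z\|_V$. Since $151t_s+302t_{s-1}=302t_s$, induction proves \eqref{bj}. Clearly, \eqref{bj} implies \eqref{nestest} for $s\le S$.

It remains to let $S\to\infty$. If $\sup_sV_s(\infty)/t_s$ is finite, the theorem holds with this supremum as $\Lambda$ and with $q_x=0$. Otherwise, fix $x$ and $\varepsilon>0$. As $\sup_sV_s(x)<\infty$, there exist $s$ and a finite $y\ge x$ with $e^{302t_s+V_s(x)-V_s(y)}<\varepsilon$. For $S\ge s$, the projection $q_x$ constructed above is then within $2\varepsilon$ of $Q_yq_xQ_y$. So, as $S$ varies, these projections form a relatively norm compact set. Their limits along a free ultrafilter have the required properties.
\end{proof}

\section{Two flags in a complemented subspace}\label{flags}

We return to $E$ and $P$. Our first task is to find a Hilbert space in which $P$ is orthogonal. For $1\le j\le6$, put
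\[
\omega_j(x)=\sup_{y\ge1}e^{-\gamma(y)}K_j(y,x).
\]
By Lemma~\ref{weights}(1), $e^{-\gamma}\le\omega_j\le e^{\gamma}$. By \eqref{compose}, for indices not exceeding $6$,
\begin{equation}\label{omega}
4n^2\omega_j(n)\le\omega_{j+1}(n),\qquad\sum_n\omega_j(n)K_1(n,x)\le\tfrac12\omega_{j+2}(x).
\end{equation}
Let $N(z)=\|(\omega_2(n)z(n))_n\|_{\ell_2}$. Then $\sum_n\omega_1(n)|z(n)|\le N(z)/2$. Since $K_1(p,n)\le e^{\gamma(p)}\omega_1(n)$, each coordinate of $Pz$ is given by an absolutely convergent series, and is continuous with respect to $N$. Thus the sequences with $N(z),N(Pz)<\infty$ form a Hilbert space under the norm
\[
\|z\|^2=N(Pz)^2+N(z-Pz)^2 .
\]
By \eqref{omega}, $\|e_n\|\le2\omega_4(n)$. Let $\HH$ be the closed span of $(e_n)$ in this space. Then
\begin{equation}\label{sandwich}
\sum_n\omega_1(n)|z(n)|\le\|z\|\le2\sum_n\omega_4(n)|z(n)|
\end{equation}
on $\HH$, and any sequence for which the right side is finite belongs to $\HH$. In particular, $Pe_m\in\HH$ by \eqref{omega}. As $P^2e_m=Pe_m$, the matrix $P$ acts on $\HH$ as an orthogonal projection. Denote its range by $\FF$.

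Let $R_x$ be the coordinate projection on $\HH$ which keeps the coordinates $m\le x$. Put $L_x=\ran R_x$, $M_x=\ker R_x$, and $G(x)=e^{3\gamma(x)}$. From \eqref{sandwich} and \eqref{gamma},
\begin{equation}\label{coord}
|z(n)|\le e^{\gamma(n)}\|z\|,\qquad\|e_n\|\le2e^{\gamma(n)},\qquad\|R_x\|,\|1-R_x\|\le G(x).
\end{equation}

\begin{proposition}\label{twoflags}
There exist $C\in\N$, an increasing family $(A_x)$, and a decreasing family $(B_x)$ of closed subspaces of $\FF$ such that, for $x\le y$ and $\|z\|\le1$,
\begin{align*}
\dist(z,L_y)&\le K_C(y,x)&&(z\in A_x),\\
\dist(Pz,A_y)&\le K_C(y,x)&&(z\in L_x),\\
\dist(z,M_x)&\le K_C(x,y)&&(z\in B_y),\\
\dist(Pz,B_x)&\le K_C(x,y)&&(z\in M_y).
\end{align*}
\end{proposition}

\begin{proof}
Let $x\le y\le\tau_t$ and $\|z\|\le1$. If $z\in L_x$, then \eqref{sandwich}, Lemma~\ref{between}, \eqref{omega} and Lemma~\ref{weights}(1) give
\begin{align*}
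\dist(Pz,L_y)&\le2\sum_{m\le x}|z(m)|K_1(y,m)\sum_{n>y}\omega_4(n)K_1(n,y)\\
&\le\fl{x}e^{3t-\Delta V_t^+}\le e^{4t-\Delta V_t^+}.
\end{align*}
If $z\in M_y$ and $m\le x$, then
\[
|(Pz)(m)|\le K_1(m,y)\sum_{n>y}K_1(y,n)|z(n)|\le K_1(m,y)e^{\gamma(y)} .
\]
Hence $\dist(Pz,M_x)\le\|R_xPz\|\le2\fl{x}e^{3t-\Delta V_t^-}\le e^{4t-\Delta V_t^-}$.

Let $Q_x^+$ and $Q_x^-$ be the orthogonal projections onto $L_x$ and $M_x^\perp$, respectively. Each of these families consists of the partial sum projections of an orthonormal basis of $\HH$. Taking adjoints in the second case, we have shown that
\[
\|(1-Q_y^\pm)PQ_x^\pm\|\le e^{4t-\Delta V_t^\pm}\qquad(x\le y\le\tau_t).
\]
The weight $V_t^\pm$ is constant beyond $\tau_t$, so it takes at most $\fl{\tau_t}+1\le e^t$ values on $\N$. By continuity of $V_t^\pm$, the blocks of $P$ satisfy the hypothesis of Lemma~\ref{lower} with $\beta=e^{4t}$. Thus $\|P\|_{V_t^\pm}\le e^{5t}$ in the respective basis.

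For each sign, apply Theorem~\ref{nest} with $V_s=V^\pm_{\theta_s}$ and $t_s=5\theta_s$, where $\theta_s=2^{s-1}\gamma(1)$. We obtain projections $q_x^\pm$, and a constant $\Lambda$ valid for both signs. Given $t\ge\gamma(y)$, choose $s$ with $t\le\theta_s<2t$. Then the right side of \eqref{nestest} is at most $e^{10\Lambda t-\Delta V_t^\pm}$. By Lemma~\ref{weights}(2), the subspaces $A_x=\ran q_x^+$ and $B_x=\ran(P-q_x^-)$ are as required.
\end{proof}

\section{A localized biorthogonal system}\label{system}

We write $\alpha\lesssim K(y,x)$ if $\alpha\le K_l(y,x)$ for some $l$ depending only on $E$ and $P$. By \eqref{compose} and \eqref{gamma}, this notation obeys two rules, which we use without comment. First, $\alpha\lesssim K(z,y)$ and $\beta\lesssim K(y,x)$ imply $\alpha\beta\lesssim K(z,x)$. Second, an estimate $\alpha\lesssim K(y,x)$ survives multiplication of $\alpha$ by a constant, or by a fixed power of $G(x)$ or $G(y)$.

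Put $\delta=1/(8G)$ and $p_0=d_0=1$. Let $p_{i+1}$ be the least $y$ such that $K_C(y,x)\le\delta(y)$ for some $x\in[p_i,y]$. Let $d_{j+1}$ be the least $y$ such that $K_C(x,y)\le\delta(y)$ for some $x\in[d_j,y]$. If there is no such $y$, this term and all later ones are $\infty$. Since $K_C$ is continuous and $K_C(x,x)\ge1$, both sequences tend to $\infty$, and increase strictly while finite. By minimality, for finite $x\le y$,
\begin{equation}\label{small}
\begin{split}
1&\lesssim K(y,x)\quad\text{if }[x,y]\text{ is covered by five intervals }[p_i,p_{i+1}],\\
1&\lesssim K(x,y)\quad\text{if }[x,y]\text{ is covered by five intervals }[d_j,d_{j+1}].
\end{split}
\end{equation}
Define $i(x)$ and $j(x)$ by $p_{i(x)}\le x<p_{i(x)+1}$ and $d_{j(x)}\le x<d_{j(x)+1}$. Let $A^i=A_{p_i}$ and $B^j=B_{d_j}$, with the following conventions: $A^i=0$ for $i<0$; $A^i=\FF$ if $p_i=\infty$; $B^j=\FF$ for $j<0$; and $B^j=0$ if $d_j=\infty$.

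For $\|z\|\le1$ and finite $p_{i+1}$, $d_{j+1}$, Proposition~\ref{twoflags} gives
\begin{equation}\label{far}
\begin{aligned}
\dist(z,L_{p_{i+1}})&\le\delta(p_{i+1})&&(z\in A^i),\\
\dist(Pz,A^{i+1})&\le\delta(p_{i+1})&&(z\in L_{p_i}),\\
\dist(z,M_{d_j})&\le\delta(d_{j+1})&&(z\in B^{j+1}),\\
\dist(Pz,B^j)&\le\delta(d_{j+1})&&(z\in M_{d_{j+1}}).
\end{aligned}
\end{equation}
In particular, $\bigcup_iA^i$ is dense in $\FF$, and $\bigcap_jB^j=0$.

\begin{lemma}\label{local}
For $x\le y$ and $\|z\|\le1$:
\begin{enumerate}
\item[(a)] if $z\in A^{i(x)+4}$, then $\dist(z,L_y)\lesssim K(y,x)$;
\item[(b)] if $z\in B^{j(y)-4}$, then $\dist(z,M_x)\lesssim K(x,y)$;
\item[(c)] if $z\in L_x$, then $\dist(Pz,A^{i(y)-4})\lesssim K(y,x)$;
\item[(d)] if $z\in M_y$, then $\dist(Pz,B^{j(x)+4})\lesssim K(x,y)$.
\end{enumerate}
Consequently, for any $x$ and $\|z\|\le1$, we have $|z(n)|\lesssim K(n,x)$ if $n\ge x$ and $z\in A^{i(x)+4}$, or if $n\le x$ and $z\in B^{j(x)-4}$. Furthermore, $\dist(Pe_m,A^{i(x)-4})\lesssim K(x,m)$ for $m\le x$, and $\dist(Pe_m,B^{j(x)+4})\lesssim K(x,m)$ for $m\ge x$.
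\end{lemma}

\begin{proof}
For (a), let $p=p_{i(x)+4}$. If $y\le p$, use \eqref{small}. Otherwise $\dist(z,L_y)\le K_C(y,p)$ by Proposition~\ref{twoflags}, and $1\lesssim K(p,x)$ by \eqref{small}. Parts (b), (c) and (d) are proved in the same way, with the intermediate points $d_{j(y)-4}$, $p_{i(y)-4}$ and $d_{j(x)+4}$. (When the index is negative, \eqref{small} applies directly.) The last assertions follow from \eqref{coord}. In (a) and (d), one lets $y$ increase to $n$ or to $m$.
\end{proof}

We now fit the two flags together. The next lemma is a quantitative form of the exchange property of operator algebras; compare \cite{AGOP}.

\begin{lemma}\label{exchange}
Let $X_0\subset X_1$ and $Y_1\subset Y_0$ be closed subspaces of $\FF$, and let $\beta\ge1$. Suppose $\|a\|\le\beta\|a+b\|$ for $a\in X_0$ and $b\in Y_1$. Suppose also that some operator $U$ on $\FF$ satisfies $\|U\|\le\beta$, $\ran U\subset X_1$, and $\ran(1-U)\subset Y_0$. Then there exists an idempotent $S$ with $\|S\|\le19\beta^3$, $X_0\subset\ran S\subset X_1$, and $Y_1\subset\ker S\subset Y_0$.
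\end{lemma}

\begin{proof}
The space $Z=X_0\oplus Y_1$ is closed, and its projection $J$ onto $X_0$ has norm at most $\beta$. Let $\Pi$ be the orthogonal projection onto $Z^\perp$, and let $T=\Pi U|_{Z^\perp}$. On $Z^\perp$, let $\Pi_1$ be the spectral projection of $TT^*$ for $[1/4,\infty)$, and let $\Pi_0=1-\Pi_1$. Then $\|\Pi_0T\|\le1/2$, and $\Pi_1=TD$ for some $D$ with $\|D\|\le2$.

Define $\Phi=UD\Pi_1+(1-U)\Pi_0:Z^\perp\to\FF$, so that $\|\Phi\|\le4\beta$. The operator $\Pi\Phi=1-T\Pi_0$ has an inverse of norm at most $3\beta$, since $(T\Pi_0)^n=T(\Pi_0T)^{n-1}\Pi_0$. Hence $\FF=Z\oplus\ran\Phi$. The idempotent with range $X_0\oplus\ran\Phi\Pi_1$ and kernel $Y_1\oplus\ran\Phi\Pi_0$ is given by
\[
Sz=J(z-\Phi\xi)+UD\Pi_1\xi,\qquad\text{where }\xi=(\Pi\Phi)^{-1}\Pi z .
\]
It has the required properties.
\end{proof}

\begin{lemma}\label{cut}
Let $y<\infty$, $i=i(y)\ge1$, and $j=j(y)\ge1$. Then there exists an idempotent $S$ on $\FF$ with $\|S\|\le152\,G(y)^3$ and
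\begin{equation}\label{contain}
A^{i-1}\subset\ran S\subset A^{i+2},\qquad B^{j+2}\subset\ker S\subset B^{j-1}.
\end{equation}
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma~\ref{exchange} with $\beta=2G(y)$. Let $a\in A^{i-1}$, $b\in B^{j+2}$, and $R=R_{p_i}$. Since $p_i\le d_{j+1}$, \eqref{far} and \eqref{coord} give $\|(1-R)a\|\le\|a\|/8$ and $\|Rb\|\le\|b\|/8$. From $a=R(a+b)-Rb+(1-R)a$ we obtain $\|a\|\le2G(y)\|a+b\|$.

Next let $R=R_{d_j}$, and note that $d_j\le p_{i+1}$. Let $U_1$ be $PR|_\FF$ followed by the orthogonal projection onto $A^{i+2}$. Let $U_2$ be $P(1-R)|_\FF$ followed by the orthogonal projection onto $B^{j-1}$. By \eqref{far}, $\|1-U_1-U_2\|\le1/4$. Take $U=U_1(U_1+U_2)^{-1}$.
\end{proof}

Put $y_0=1$ and $S_0=0$. Given a finite $y_r$, write $i_r=i(y_r)$ and $j_r=j(y_r)$, and let
\[
y_{r+1}=\max\{p_{i_r+3},d_{j_r+3}\}.
\]
If $y_{r+1}$ is finite, let $S_{r+1}$ be given by Lemma~\ref{cut} at this point. Otherwise put $S_{r+1}=1$, and stop. By \eqref{contain}, which also holds for $S_0$, the ranges of the $S_r$ increase and their kernels decrease. Thus the $\pi_r=S_{r+1}-S_r$ are mutually annihilating idempotents.

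\begin{proposition}\label{localized}
Each space $\pi_r\FF$ has a Riesz basis $(f_\nu)$, with coefficient functionals $\phi_\nu=\phi_\nu\pi_r\in\FF^*$, and there are points $x_\nu\in[1,\infty)$, such that
\begin{equation}\label{goal}
|f_\nu(n)|\lesssim K(n,x_\nu),\qquad|\phi_\nu(Pe_m)|\lesssim K(x_\nu,m)
\end{equation}
for all $m,n,\nu,r$. Moreover, each $f_\nu$ lies in some $A^{i(x')+4}$, and each $\phi_\nu$ vanishes on some $B^{j(x'')+4}$.
\end{proposition}

\begin{proof}
Write $y=y_{r+1}$. There are two cases.

\emph{Case 1: $y=d_{j_r+3}$.} By \eqref{small}, $1\lesssim K(x,x')$ for finite $x\le x'$ in $[y_r,y]$. Consider the chain
\[
\ran S_r\subset A^{i_r+2}\subset\dots\subset A^{i_{r+1}-1}\subset\ran S_{r+1}.
\]
If $y=\infty$, let it run through all $A^i$ with $i\ge i_r+2$. Intersect the chain with $\ker S_r$, and choose an orthonormal basis of $\pi_r\FF$ adapted to the resulting chain. For a vector $f$ of this basis, let $\phi=\langle\pi_r\,\cdot\,,f\rangle$.

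There are consecutive members $X\subset X'$ of the original chain such that $f\in X'$ and $\phi|_X=0$. Choose $x=y_r$ for the first pair, $x=y$ for the last pair (when $y<\infty$), and $x=p_i$ for the pair $A^i\subset A^{i+1}$. Then $x\in[y_r,y]$ is finite, $A^{i(x)-1}\subset X$, and $X'\subset A^{i(x)+2}$. Also $f\in\ker S_r\subset B^{j(x)-4}$. By Lemma~\ref{local}, $|f(n)|\lesssim K(n,x)$.

If $m>y$, we use that $\phi$ vanishes on $\ker S_{r+1}\supset B^{j(y)+2}$, and has norm $O(G(y)^3)$. Lemma~\ref{local} gives $|\phi(Pe_m)|\lesssim K(y,m)$. Since $1\lesssim K(x,y)$, it follows that $|\phi(Pe_m)|\lesssim K(x,m)$.

If $m\le y$, write $Pe_m=z_1+z_2$, with $z_1\in\ran S_{r+1}$ and $z_2\perp\ran S_{r+1}$. If $y=\infty$, then $z_2=0$. Otherwise $\|z_2\|\le\dist(Pe_m,A^{i(y)-1})\lesssim K(y,m)$, and so $|\phi(z_2)|\lesssim K(x,m)$ as before. On $\ran S_{r+1}$, the norm of $\phi$ is at most $\|1-S_r\|=O(G(x)^3)$. Thus
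\[
|\phi(z_1)|\le\|1-S_r\|\dist(Pe_m,X)\lesssim K(x,m).
\]
The last step follows from Lemma~\ref{local} for $m\le x$, and from \eqref{coord} and $1\lesssim K(x,m)$ for $x<m\le y$.

\emph{Case 2: $y=p_{i_r+3}>d_{j_r+3}$.} Now $1\lesssim K(x',x)$ for finite $x\le x'$ in $[y_r,y]$. Consider the chain
\[
\ker S_r\supset B^{j_r+2}\supset\dots\supset B^{j_{r+1}-1}\supset\ker S_{r+1},
\]
running through all $B^j$ with $j\ge j_r+2$ if $y=\infty$. Choose an orthonormal basis of $\ker S_r\ominus\ker S_{r+1}$ adapted to it. For a vector $g$ of this basis, put $f=S_{r+1}g$ and $\phi=\langle(1-S_r)\,\cdot\,,g\rangle$. Since $S_{r+1}$ maps $\ker S_r\ominus\ker S_{r+1}$ isomorphically onto $\pi_r\FF$, these are a Riesz basis and its coefficient functionals.

Let $g\in X\ominus X'$, where $X\supset X'$ are consecutive members of the chain. Choose $x=y_r$, $x=y$, or $x=d_j$, as in Case 1. Then $X\subset B^{j(x)-1}$ and $B^{j(x)+2}\subset X'$. The functional $\phi$ has norm $O(G(x)^3)$. It vanishes on $X'$, and on $\ran S_r\supset A^{i(x)-4}$. By Lemma~\ref{local}, $|\phi(Pe_m)|\lesssim K(x,m)$.

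If $n>y$, we use that $f\in A^{i(y)+2}$ has norm $O(G(y)^3)$. Hence $|f(n)|\lesssim K(n,y)$. Since $1\lesssim K(y,x)$, it follows that $|f(n)|\lesssim K(n,x)$.

If $n\le y$, write $f=g-(1-S_{r+1})g$. The second term is zero if $y=\infty$. Otherwise it lies in $B^{j(y)-1}$ and has norm $O(G(y)^3)$. So its $n$-th coordinate is $\lesssim K(n,y)$, and therefore $\lesssim K(n,x)$. Finally, $|g(n)|\lesssim K(n,x)$. This follows from Lemma~\ref{local} for $n\le x$, and from \eqref{coord} and $1\lesssim K(n,x)$ for $x<n\le y$.

For the last assertion, take $x'=x''=y$ if $y$ is finite, and $x'=x''=x$ otherwise. In the latter situation, note that $B^{j_r+3}=0$ in Case 1, and $A^{i_r+3}=\FF$ in Case 2.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{similar}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Collect the vectors $f_\nu$ of Proposition~\ref{localized} over all $r$. We show that they form a basis of $PE$. Let \eqref{goal} hold with $K_l$. Then
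\[
|f_\nu|_k\le\sum_n\frac{a_k(n)}{a_{k+1}(n)}\,a_{k+l+1}(x_\nu)\le a_{k+l+1}(x_\nu).
\]
So $f_\nu\in E$. As $Pf_\nu=f_\nu$ coordinatewise, $f_\nu\in PE$. Define $f_\nu^*(z)=\sum_m\phi_\nu(Pe_m)z(m)$ for $z\in E$. By \eqref{goal}, $|f_\nu^*(z)|\le|z|_{k+l}/a_k(x_\nu)$ for every $k$. With $L=2l+1$, we obtain
\begin{equation}\label{equi}
|f_\nu^*(z)|\,|f_\nu|_k\le|z|_{k+L}.
\end{equation}

Next we check that $f_\mu^*(f_\nu)=\phi_\mu(f_\nu)=\delta_{\mu\nu}$. Since $\phi_\mu(PR_\xi f_\nu)\to f^*_\mu(f_\nu)$ as $\xi\to\infty$, it suffices to show that $\phi_\mu(P(1-R_\xi)f_\nu)\to0$. Suppose $f_\nu\in A^{i(x')+4}$, and $\phi_\mu$ vanishes on $B^{j(x'')+4}$. By Lemma~\ref{local}(a),(d) and \eqref{coord}, for some $l'$ and all large $\xi$,
\[
|\phi_\mu(P(1-R_\xi)f_\nu)|\le\|\phi_\mu\|\,\|f_\nu\|\,K_{l'}(x'',\xi)K_{l'}(\xi,x').
\]
This tends to $0$ by \eqref{round}.

Absolute convergence of the expansions now follows by a counting argument in the spirit of Dynin and Mityagin. Given $n$ distinct indices, choose a non-trivial combination $z=\sum\xi_\nu f_\nu$ over them whose first $n-1$ coordinates vanish. Let $\nu$ maximize $|\xi_\nu||f_\nu|_{k+L+2}$. By \eqref{equi} and Lemma~\ref{normal},
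\[
|\xi_\nu||f_\nu|_k\le|z|_{k+L}\le n^{-4}|z|_{k+L+2}\le n^{-3}|\xi_\nu||f_\nu|_{k+L+2}.
\]
Thus fewer than $n$ of the ratios $|f_\nu|_k/|f_\nu|_{k+L+2}$ exceed $n^{-3}$, and the sum $C_k$ of all these ratios is finite. By \eqref{equi} again,
\[
\sum_\nu|f_\nu^*(z)|\,|f_\nu|_k\le C_k|z|_{k+2L+2}.
\]
Hence $P'z=\sum_\nu f_\nu^*(z)f_\nu$ defines a continuous operator on $E$.

It remains to show that $P'e_m=Pe_m$. The terms of the series for $P'e_m$ which come from $\pi_0,\dots,\pi_{r-1}$ add up to $S_rPe_m$ in $\HH$, and hence coordinatewise. If some $S_r$ equals $1$, we are done. Otherwise $y_r\to\infty$. For $y_r\ge m$, the vector $(1-S_r)Pe_m$ lies in $B^{j_r-1}$, and its norm is at most
\[
\|1-S_r\|\dist(Pe_m,A^{i_r-1})\lesssim K(y_r,m).
\]
By Lemma~\ref{local}, for $n\le y_r$ its $n$-th coordinate is at most $K_{l'}(n,y_r)K_{l'}(y_r,m)$ in modulus, where $l'$ is independent of $r$. This tends to $0$ by \eqref{round}. Therefore $P'=P$, and the biorthogonal system $(f_\nu,f_\nu^*)$ is an absolute basis of $PE$.
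\end{proof}

\begin{proof}[Proof of Theorem~\ref{similar}]
By the preceding proof, $PE$ and $(1-P)E$ have absolute bases. Their union is a basis of $E$. By fact (3) of Section~\ref{kothe}, some automorphism $T$ maps it onto a permutation of non-zero multiples of the vectors $e_m$. Let $I$ be the set of indices corresponding to the basis of $PE$.
\end{proof}

\begin{remark}
By Theorem~\ref{similar}, an infinite dimensional complemented subspace of $E$ again has a regular basis. If $E$ is a nuclear power series space, such a subspace is isomorphic to a power series space of the same type.
\end{remark}

\begin{remark}
Regularity is essential to our argument, through Lemmas \ref{between} and \ref{weights}. We make no claim about spaces without a regular basis.
\end{remark}

\end{document}
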